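\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}

\title{Imaginary quadratic fields of a given class number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R29; Secondary 11R11, 11R23, 11R45, 11M20}
\keywords{class number problem, imaginary quadratic fields, Milnor invariants, governing fields,
Iwasawa main conjecture}

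\begin{document}

\begin{abstract}
We show that the number of imaginary quadratic fields with class number $h$ is
$O\bigl(h^2/(\log h)^{5/4-\varepsilon}\bigr)$. We assume the Riemann hypothesis for Dedekind zeta functions,
of which proofs have recently been announced. The earlier bounds, due to Soundararajan and Lamzouri, come from
the distribution of $L(1,\chi)$ and stop at the exponent $1$ of the logarithm. To pass this point we prove that
the size of a class number cannot conspire with its last binary digits. The main conjecture of Iwasawa theory
expresses class numbers as $2$-adic determinants, a reciprocity law for Milnor invariants turns differences of
their digits into Frobenius symbols, and these symbols still oscillate when $L(1,\chi)$ is confined to a very
short interval. As a consequence, for any two odd primes $p$ and $q$, almost every imaginary quadratic field has
a class number with a prime factor other than $2$, $p$ and $q$.
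\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\cF(h)$ be the number of imaginary quadratic fields with class number $h$. The class number problem of
Gauss asks for these fields. Watkins \cite{Watkins} listed them for $h\le100$, and Kimura \cite{Kimura}, using
the recent exclusion of Landau--Siegel zeros, for $h\le2000$. For general $h$ the question becomes the size of
$\cF(h)$. Soundararajan \cite{Sound} conjectured that $h/\log h\ll\cF(h)\ll h\log h$, and Holmin, Jones,
Kurlberg, McLeman and Petersen \cite{HJKMP} proposed an asymptotic formula for odd $h$. Far less has been proved.
Since the discriminants have size about $h^2$, the trivial bound is about $h^2$. Soundararajan showed that
\[
\cF(h)\ll\frac{h^2(\log\log h)^4}{\log h},
\]
and the mean value theorem of Lamzouri \cite{Lamzouri} lowers the exponent $4$ to $3$. Both arguments use complex
moments of $L(1,\chi)$. For conductors up to $X$ these resolve the distribution of $L(1,\chi)$ only down to the
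scale $(\log X)^{-1+o(1)}$. We know of no bound valid for all $h$ with a larger power of $\log h$, even under the
generalized Riemann hypothesis.

By ERH we mean the Riemann hypothesis for all Dedekind zeta functions. It includes the Riemann hypothesis for
Dirichlet $L$-functions. Proofs of ERH were announced in late 2026 by OpenAI and by Liu \cite{Liu1,Liu2}, whose
introductions describe the history, including the work of Alp\"oge with Claude. These texts are unrefereed and
we have not verified them, so we keep ERH as a stated hypothesis. It reduces the class number problem for each
single $h$ to a finite search. It does not by itself say how often a value is repeated, which is the subject of
this paper.

\begin{theorem}\label{thm:count}
Assume ERH, and let $\varepsilon>0$. Uniformly for $h\ge1$ and $X\ge3$, the number of imaginary quadratic fields
with discriminant at most $X$ in absolute value and class number $h$ is
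$O_\varepsilon\bigl(X(\log X)^{-5/4+\varepsilon}\bigr)$.
\end{theorem}

With Littlewood's lower bound for $L(1,\chi)$ this gives our main result.

\begin{theorem}\label{thm:main}
Assume ERH. For every $\varepsilon>0$ and $h\ge2$,
\[
\cF(h)\ll_\varepsilon\frac{h^2}{(\log h)^{5/4-\varepsilon}}.
\]
\end{theorem}

The earlier bounds show that class numbers are rarely composed of $2$ and one given odd prime, and they just
fail for two odd primes. An exponent larger than $1$ settles that case.

\begin{corollary}\label{cor:smooth}
Assume ERH. Fix $C\ge1$, $\varepsilon>0$ and odd primes $p,q$. Among the imaginary quadratic fields with
discriminant at most $X$ in absolute value,
\begin{enumerate}
\item[(a)] $O\bigl(X(\log X)^{-5/4+\varepsilon}\bigr)$ have a class number with odd part at most $C$;
\item[(b)] $O\bigl(X(\log X)^{-1/4+\varepsilon}\bigr)$ have a class number $2^ap^bq^cm$ with $m\le C$.
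\end{enumerate}
\end{corollary}

The count in (a) goes back to a question of Rosen and Silverman \cite{RS}, and was bounded in \cite{Sound} by
$X(\log X)^{-1+o(1)}$. We do not obtain a power saving in Theorem~\ref{thm:main}, and the conjectured order of
$\cF(h)$ remains far away. Section~\ref{sec:results} explains where the method stops.

The equation $h(-d)=h$ is both a real and a $2$-adic condition on $d$. The real condition saves the known factor
$\log X$. We show that, outside a thin set of $d$, the $2$-adic condition saves a further factor $2$ for most of
the prime factors of $d$, and that the two savings multiply. This requires control of the odd part of $h(-d)$
modulo a growing power of $2$. The structure of the $2$-class group does not give this, and we take it from the
main conjecture.

Several ideas are borrowed. Varying the prime factors of $d$ in pairs, and detecting the resulting differences
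by governing fields, is the method of Smith \cite{Smith} for $2$-class groups. The presentation of the Galois
group is due to Koch \cite{Koch}. Its Fox derivatives and Milnor invariants were related to class groups by
Morishita \cite{Morishita} and to Iwasawa polynomials by Mizusawa \cite{Mizusawa}. Our reciprocity law is
modelled on Milnor's cyclic symmetry for links \cite{Milnor}, and our use of the Cauchy--Schwarz inequality on
that of Babai, Nisan and Szegedy \cite{BNS}.

Section~\ref{sec:det} writes the class number as a determinant. Section~\ref{sec:rec} proves the reciprocity
law, and Section~\ref{sec:osc} deduces cancellation from it. Section~\ref{sec:redei} bounds the exceptional set,
Section~\ref{sec:digits} carries out the count, and Section~\ref{sec:results} completes the proofs.

\subsection*{Notation}
The letters $p,q,\ell$ denote primes, and $\omega(d)$ is the number of prime factors of $d$. If $-d<-4$ is a
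fundamental discriminant, $h(-d)$ is its class number and $\chi=\bigl(\frac{-d}{\cdot}\bigr)$, so that
$h(-d)=L(0,\chi)=\sqrt d\,L(1,\chi)/\pi$. We write $[a/p]\in\F_2$ for the Legendre symbol and $(a,b)_2\in\F_2$
for the $2$-adic Hilbert symbol, both additively. Dirichlet characters are Galois characters through arithmetic
Frobenius, $\kappa$ is the $2$-adic cyclotomic character, and $\xi_q$ is the $\F_2$-valued character of
$\Q(\sqrt q)$. An average is denoted by $\E$. We fix $0<\varepsilon<1/10$, take $X$ large, and put
\[
L=\lceil\log\log X\rceil,\qquad T=(\log X)^{1-2\varepsilon}.
\]
Implied constants, including those in $o(\cdot)$, depend at most on $\varepsilon$, except in
Corollary~\ref{cor:smooth}. ERH is assumed from Section~\ref{sec:osc} on.

\section{A determinant for the class number}\label{sec:det}

\subsection{Generators and relations}
For a finite set $S$ of odd primes, let $G_S$ be the Galois group of the maximal totally real pro-$2$ extension
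of $\Q$ unramified outside $S\cup\{2\}$. Let $F_S$ be the free pro-$2$ group on generators $x_q$,
$q\in S\cup\{2\}$. Let $G$ and $F$ be the inverse limits over $S$, the transition maps of the $F_S$ sending the
extra generators to $1$.

Fix a decomposition group at each prime $q$, with maximal pro-$2$ quotient $D_q$. For odd $p$, the group $D_p$
is generated by a Frobenius element $\sigma_p$ and a generator $\tau_p$ of inertia, with the single relation
$\sigma_p\tau_p\sigma_p^{-1}=\tau_p^p$. The group $D_2$ has three generators and one relation $\mathsf r$, a word
in the Frattini subgroup \cite[Ch.~VII, \S5]{NSW}. Let $\tau_2$ be an element of inertia at $2$ with
$\kappa(\tau_2)=5$. Then $\xi_q(\tau_{q'})=\delta_{qq'}$. Hence $x_q\mapsto\tau_q$ defines surjections $F\to G$
and $F_S\to G_S$ which are isomorphisms on Frattini quotients.

Choose once and for all lifts $y_p\in F$ of the images of the $\sigma_p$, and lifts $z_1,z_2,z_3\in F$ of the
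images of the generators of $D_2$. Put
\[
r_p=y_px_py_p^{-1}x_p^{-p}\quad(p\text{ odd}),\qquad r_2=\mathsf r(z_1,z_2,z_3).
\]
We use the same letters for the images in $F_S$.

\begin{lemma}\label{lem:pres}
\begin{enumerate}
\item[(a)] The kernel of $F_S\to G_S$ is normally generated by the $r_q$, $q\in S\cup\{2\}$, with any one of
them omitted.
\item[(b)] Let $\mathfrak A=\F_2[[F_S]]$, and let $a\otimes b$ act on $\mathfrak A$ by $u\mapsto aub$. There are
$t_p\in\mathfrak A\widehat\otimes\mathfrak A$ of augmentation $1$ with
\begin{equation}\label{eq:identity}
r_2-1=\sum_{p\in S}t_p\cdot(r_p-1).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is Koch's argument \cite[Ch.~6, 11]{Koch}. Let $N$ be the kernel. Transgression identifies the dual of
$N/N^2[N,F_S]$ with $H^2(G_S,\F_2)$, and a class that annihilates $r_q$ restricts to zero on $D_q$. So consider a
class that vanishes on $D_q$ for all but one $q\in S\cup\{2\}$. Its inflation to the Brauer group of $\Q$ also
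vanishes at $\infty$ and at the unramified primes, hence is zero by reciprocity. Thus the absolute Galois group
lifts to the corresponding central extension of $G_S$. After a quadratic twist, the lift is unramified outside
$S\cup\{2\}$ and trivial on complex conjugation. It then splits the extension, so the class is zero.

(b) The group $G_S^{\rm ab}$ has $\Z_2$-rank $1$, so at least $|S|$ relations are needed. By (a), the $r_p$,
$p\in S$, are a basis of $N/N^2[N,F_S]$, and any one of them can be exchanged for $r_2$. Therefore
$r_2\equiv\prod_{p\in S}r_p$. Let $\mathfrak m$ be the augmentation ideal of $\mathfrak A$ and $\mathfrak n$ the
closed ideal generated by the $r_p-1$. The map $u\mapsto u-1$ is a homomorphism from $N/N^2[N,F_S]$ to
$\mathfrak n/(\mathfrak{mn}+\mathfrak{nm})$, and \eqref{eq:identity} follows.
\end{proof}

\subsection{The main conjecture}
We have $G_S^{\rm ab}=\tau_2^{\Z_2}\times H_S$, where the finite group $H_S$ is generated by the $\tau_p$,
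$p\in S$. Put $\Lambda_S=\Z_2[[G_S^{\rm ab}]]=\Z_2[H_S][[\tau_2-1]]$. Let $\zeta_S$ be the Kubota--Leopoldt
pseudo-measure, so that
\[
(\psi\kappa)(\zeta_S)=L(0,\psi)\prod_{q\in S\cup\{2\}}(1-\psi(q))
\]
for odd primitive Dirichlet characters $\psi$ of $2$-power order unramified outside $S\cup\{2\}$. Let
$\mathfrak X_S$ be the abelianization of $[G_S,G_S]$. We use two known facts.
\begin{enumerate}
\item[(M1)] The element $\mathcal Z_S=\frac12(\tau_2-1)\zeta_S$ lies in $\Lambda_S$, and $\mathcal Z_\emptyset$ is
a unit. For $p\notin S$, the image of $\mathcal Z_{S\cup\{p\}}$ in $\Lambda_S$ is $(1-\sigma_p/p)\mathcal Z_S$
\cite[Ch.~7, 12]{Washington}.
\item[(M2)] For a character $\psi$ of $H_S$, the characteristic polynomial of $\tau_2-1$ on the $\psi$-part of
$\mathfrak X_S\otimes\overline\Q_2$ is the distinguished polynomial of $\psi(\zeta_S)$ if $\psi\ne1$, and of
$\psi(\mathcal Z_S)$ if $\psi=1$.
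\end{enumerate}
Statement (M2) is the main conjecture over $\Q$ at the prime $2$ \cite{Wiles,Greither}, with the Euler factors
at $S$ removed in the usual way \cite[Ch.~XI]{NSW}. It makes no assertion about $\mu$-invariants.

The Fox derivatives of $g\in F_S$ are defined by $g-1=\sum_q(\partial g/\partial x_q)(x_q-1)$ in $\Z_2[[F_S]]$.
Let $J$ be the square matrix over $\Lambda_S$, indexed by $S\cup\{2\}$, with $J_{2q}=\partial r_2/\partial x_q$
and, for odd $p$,
\begin{equation}\label{eq:fox}
J_{pq}=-\frac1p\frac{\partial r_p}{\partial x_q}
=-\frac1p\Bigl((1-\tau_p)\frac{\partial y_p}{\partial x_q}
+\delta_{pq}\bigl(\sigma_p-1-\tau_p-\dots-\tau_p^{p-1}\bigr)\Bigr).
\end{equation}
Let $\Delta_S(a,b)$ be the cofactor of its entry $(a,b)$. Setting $\tau_p=1$ turns row $p$ into $1-\sigma_p/p$
times the $p$-th unit vector. So the cofactors change with $S$ by the same rule as $\mathcal Z_S$.

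\begin{lemma}\label{lem:unit}
For each odd prime $p_*$ there is a unit $U\in\varprojlim\Lambda_S$ such that
$\frac12(1-\tau_{p_*})\zeta_S=U\Delta_S(p_*,p_*)$ for all $S\ni p_*$.
\end{lemma}

\begin{proof}
Let $\mathfrak Y$ be the module with generators indexed by $S\cup\{2\}$ and the rows of $J$ as relations. By
Lemma~\ref{lem:pres}(a), any one row is redundant. There is an exact sequence
$0\to\mathfrak X_S\to\mathfrak Y\to I_S\to0$, where $I_S$ is the augmentation ideal of $\Lambda_S$ and the
generator $q$ maps to $\tau_q-1$ \cite[Ch.~V, \S6]{NSW}. Let $\mathfrak Y'$ be the quotient of $\mathfrak Y$ by
the generator $2$. As $\tau_2-1$ is not a zero divisor, the sequence
\[
0\to\mathfrak X_S\to\mathfrak Y'\to I_S/(\tau_2-1)\Lambda_S\to0
\]
is exact. Its last term is the augmentation ideal of $\Z_2[H_S]$, which contributes a factor $\tau_2-1$ for each
$\psi\ne1$. Both $\Delta_S(p_*,2)$ and $\Delta_S(2,2)$ generate the Fitting ideal of $\mathfrak Y'$, so they differ
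by a unit. By (M2), $\psi(\Delta_S(2,2))$ and $\psi(\mathcal Z_S)$ have the same distinguished polynomial for every
$\psi$.

The images of $\Delta_S(2,2)$ and $\mathcal Z_S$ in $\F_2[[\tau_2-1]]$ are unit multiples of
$\prod_{p\in S}(1-\sigma_p)\ne0$. By Weierstrass preparation over the complete local ring $\Z_2[H_S]$, each of
the two elements is a unit times a distinguished polynomial. These two polynomials agree under every $\psi$, so
they are equal. Hence $\mathcal Z_S=-U_S\Delta_S(p_*,2)$ for a unit $U_S$. It is unique, because $\mathcal Z_S$ is
not a zero divisor. Nor are the factors $1-\sigma_p/p$, so the $U_S$ are compatible. Finally, $J$ annihilates the
column $(\tau_q-1)_q$, which gives
$(\tau_{p_*}-1)\Delta_S(p_*,2)=(\tau_2-1)\Delta_S(p_*,p_*)$.
\end{proof}

\subsection{The formula}
Let $-d<-4$ be fundamental, let $p_*\mid d$ be an odd prime, and let $\cJ$ be the set of primes dividing $2d$
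other than $p_*$. The character $\rho=\chi\kappa$ is even, so it is a character of $G$ and of $F$. We have
$\rho(x_p)=-1$ for odd $p\mid d$ and $\rho(x_p)=1$ for the other odd $p$. Also $\rho(x_2)=-5$ if $8\mid d$, and
$\rho(x_2)=5$ otherwise.

\begin{proposition}\label{prop:det}
There are $b_1,b_2,b_3\in\Z_2$, depending only on the class of $d$ in $\Q_2^\times/\Q_2^{\times2}$, such that the
matrix $A=(A_{pq})_{p,q\in\cJ}$ given by
\begin{equation}\label{eq:A}
\begin{aligned}
A_{pq}&=-\frac1p\Bigl(\rho\Bigl(\frac{\partial y_p}{\partial x_q}\Bigr)+\delta_{pq}\frac{\rho(y_p)-1}2\Bigr)
\quad(p\text{ odd}),\\
A_{2q}&=\sum_{a=1}^3b_a\,\rho\Bigl(\frac{\partial z_a}{\partial x_q}\Bigr)
\end{aligned}
\end{equation}
satisfies
\[
h(-d)=2^{\omega(d)-1}\rho(U)\det A.
\]
Modulo $2$ we have $A_{pq}\equiv[q/p]$ for odd $p\ne q$, and $A_{pp}\equiv[(d/p)/p]$ for odd $p$. Moreover
$A_{2q}\equiv(q,-d)_2$ if $d$ is even, and $A_{2q}\equiv(q,5)_2=\delta_{2q}$ if $d$ is odd.
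\end{proposition}

\begin{proof}
For odd $p$, \eqref{eq:fox} gives $\rho(J_{pq})=2A_{pq}$. For $g\in F$ we have
$\rho(\partial g/\partial x_q)\equiv\xi_q(g)$ and $(\rho(g)-1)/2\equiv\sum_qv_q(d)\xi_q(g)$ modulo $2$. This gives
the congruences for odd $p$.

Let $\mathsf r_1,\mathsf r_2,\mathsf r_3$ be the Fox derivatives of $\mathsf r$, so that
$J_{2q}=\sum_a\mathsf r_a\,\partial z_a/\partial x_q$. If $d$ is even, put $b_a=\rho(\mathsf r_a)/2$. If $d$ is odd,
evaluate $\mathsf r_a$ at $\kappa$ times the universal unramified character of $D_2$, which sends Frobenius to a
variable $\sigma$. The result vanishes at $\sigma=1$, because $H^2(D_2,\Z_2(1))=\Z_2$. So it has the form
$(1-\sigma)b_a(\sigma)$, and we put $b_a=b_a(\chi(2))$. In both cases $(b_a\bmod2)$ represents a connecting map
$H^1(D_2,\F_2)\to H^2(D_2,\F_2)$. For even $d$ it is that of the module $\mu_4\otimes\chi$, namely cup product with
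$\chi$. For odd $d$ it is that of $\F_2[\sigma]/(\sigma-1)^2$, namely cup product with the unramified quadratic
character. Applying it to $\xi_q$ gives the congruences for $A_{2q}$.

Now apply $\rho$ to Lemma~\ref{lem:unit}, with $S$ the set of odd primes dividing $d$. We obtain
\[
(1-\chi(2))\,h(-d)=(1-\chi(2))\,2^{\omega(d)-1}\rho(U)\det A.
\]
This proves the formula unless $\chi(2)=1$. In that case let $n\ge1$. By Chebotarev's theorem there is a prime
$\ell\equiv1\pmod{2^{n+3}}$ with $\chi(\ell)=-1$ modulo which $2$ is not a fourth power. Let $\psi$ be the projection
of $(\Z/\ell)^\times/\{\pm1\}$ onto its maximal $2$-quotient $C$. Then $\sigma=\psi(2)$ has order divisible by
$2^n$. Apply $\rho\psi$, with values in $\Z_2[C]$, to Lemma~\ref{lem:unit} for $S\cup\{\ell\}$. This gives
$(1-\sigma)\theta=(1-\sigma)(\rho\psi)(U)\Delta'$, where
\[
\theta=\sum_{\substack{0<a<d\ell\\(a,d\ell)=1}}\Bigl(\frac12-\frac a{d\ell}\Bigr)\chi(a)\psi(a)\in\tfrac12\Z_2[C]
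\]
and $\Delta'$ is the cofactor formed with $b_a(\sigma)$ in place of $\mathsf r_a$. So
$2\theta-2(\rho\psi)(U)\Delta'\in\Z_2[C]$ is invariant under $\sigma$, and its augmentation is divisible by $2^n$.
As $1-\chi(\ell)=2$, that augmentation is $4\bigl(h(-d)-2^{\omega(d)-1}\rho(U)\det A\bigr)$. Let $n\to\infty$.
\end{proof}

We shall know nothing about $U$ except that, once $p_*$ is fixed, it does not depend on $d$.

\section{A reciprocity law for cubes of primes}\label{sec:rec}

In this section $S$ is the set of odd primes up to $X^2$. We identify $\F_2[[F_S]]$ with the ring of
noncommutative power series in the $Y_q=x_q-1$. Let $n\ge3$ and $I=\{0,1,\dots,n\}$. For distinct primes
$p_0,\dots,p_n\in S$ and $u\ne v$ in $I$, let $M_{uv}\in\F_2$ be the sum of the coefficients in $y_{p_u}$ of the
monomials $Y_{p_{i_1}}\cdots Y_{p_{i_n}}$, where $i_1\dots i_n$ runs over the orderings of $I\setminus\{u\}$ that end
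in $v$. Put $M_{uu}=0$. For a fixed matrix $Q=(Q_{uv})_{u,v\in I}$ over $\F_2$ we study
\[
\Theta(p_0,\dots,p_n)=\tr(QM)=\sum_{u\ne v}Q_{vu}M_{uv}.
\]

\subsection{Good configurations}
A \emph{word} is a sequence of distinct letters from $I$. For $u,v\in I$, its \emph{$(u,v)$-shape} is obtained by
replacing each maximal block of letters outside $\{0,u,v\}$ by a single star. A \emph{class} consists of all words
with a given set of letters and, for one given pair $(u,v)$, a given $(u,v)$-shape.

The words are a basis of an $\F_2$-algebra under concatenation, a product with a repeated letter being $0$. The
elements whose coefficients add up to $0$ on every class form an ideal, since the shape of a product is
determined by the shapes of its factors. Let $\cB$ be the quotient and $e_i$ the image of the letter $i$. Then
$\cB=\bigoplus_{K\subset I}\cB_K$ according to the set of letters, and $\dim\cB_K=O(n^2)$. We write $b_K$ for the
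components of $b\in\cB$.

A \emph{configuration of stage $i$}, $0\le i\le n$, consists of distinct primes $p_0,\dots,p_n$,
$p_1',\dots,p_i'$ in $S$. Both $p_a$ and $p_a'$ have \emph{index} $a$. The $2^i$ \emph{vertices} of the
configuration are obtained by selecting one prime of each index. Define a homomorphism
$\varphi\colon\F_2[[F_S]]\to\cB$ by $\varphi(Y_p)=e_a$ if $p$ has index $a$, and $\varphi(Y_q)=0$ for the other
$q$. The configuration is \emph{good} if, for every nonempty $K\subset\{1,\dots,i\}$ and every prime $p$ of the
configuration whose index is not in $K$,
\begin{enumerate}
\item[(G1)] $\varphi(y_p)_K=0$, except possibly when $p=p_0$ and $K=I\setminus\{0\}$;
\item[(G2)] if $p\ne p_0$, the components of $(\varphi\otimes\varphi)(t_p)$ in $\cB_{K_1}\otimes\cB_{K_2}$ vanish
whenever $K=K_1\sqcup K_2$;
\item[(G3)] $\varphi(z_a)_K=0$ for $a=1,2,3$.
\end{enumerate}
The only conditions that involve $p_0$ are those in (G1) with $p=p_0$.

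For an ordering $w$ of $I\setminus\{0\}$, let $c(w)$ be the sum of the $Q_{vu}$ over the pairs in which $u$
immediately follows $v$ in the cyclic word $0w$. Each such condition is a condition on the $(u,v)$-shape. So $c$
defines a linear form on $\cB_{I\setminus\{0\}}$.

\subsection{The law}

\begin{lemma}\label{lem:rec}
For a good configuration of stage $n$, the sum of $\Theta$ over the vertices equals
$c\bigl(\varphi(y_{p_0})_{I\setminus\{0\}}\bigr)$.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be the sum of $\varphi(y_p)_{I\setminus\{i\}}$ over the primes $p$ of index $i$. We first show that
\begin{equation}\label{eq:cyclic}
\sum_{i\in I}(e_i\lambda_i+\lambda_ie_i)=0.
\end{equation}
Apply $\varphi$ to \eqref{eq:identity}. Each ideal $(e_i)$ has square zero. By (G3), the $\varphi(z_a)$ lie in the
elementary abelian group $1+(e_0)$, so $\varphi(r_2)=1$. Also $\varphi(r_p)=1$ for $p$ outside the configuration.
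If $p$ has index $i$, then
\begin{equation}\label{eq:rp}
\varphi(r_p)-1=\varphi(y_p)\,e_i\,\varphi(y_p)^{-1}+e_i.
\end{equation}
For $i\ne0$, (G1) gives $\varphi(y_p)\equiv1+\eta\pmod{(e_i)}$ with $\eta\in(e_0)$. So \eqref{eq:rp} equals
$\eta e_i+e_i\eta$, which involves both letters $0$ and $i$. By (G2), $t_p$ acts on it as the identity. For $i=0$,
\eqref{eq:rp} equals $\lambda_0e_0+e_0\lambda_0\in\cB_I$, on which $t_p$ again acts as the identity. Taking
components in $\cB_I$ gives \eqref{eq:cyclic}.

Represent each $\lambda_i$ by a combination of words. For a cyclic ordering $\mathcal C$ of $I$, let
$\mu_{\mathcal C}(i)$ be the coefficient in $\lambda_i$ of the word read from $\mathcal C$ after the letter $i$. Cut
$\mathcal C$ between two neighbours $i,i'$. The resulting word has coefficient
$\mu_{\mathcal C}(i)+\mu_{\mathcal C}(i')$ on the left of \eqref{eq:cyclic}.

Fix $u\ne v$, and let $\sum'$ denote summation over the $\mathcal C$ in which $u$ immediately follows $v$. The sum of
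$M_{uv}$ over the vertices is $\sum'\mu_{\mathcal C}(u)$. We claim that it equals $\sum'\mu_{\mathcal C}(0)$. We may
assume $u\ne0$. Cut each of these $\mathcal C$ at every place on the arc leading from $u$ to $0$. For $v\ne0$ we
obtain exactly the orderings of $I$ that contain the block $vu$ to the right of $0$. For $v=0$ we obtain those that
begin with $u$ and end with $0$. Either set is a union of classes, so by \eqref{eq:cyclic} its coefficients add up
to $0$. For each $\mathcal C$ they telescope to $\mu_{\mathcal C}(u)+\mu_{\mathcal C}(0)$, which proves the claim.
Multiply by $Q_{vu}$ and sum over $u\ne v$.
\end{proof}

Put $\Omega=Q+Q^\tp$. We call $Q$ \emph{nondegenerate} if there are distinct $s,u,v\ne0$ with
\begin{equation}\label{eq:nondeg}
\Omega_{0u}+\Omega_{0v}+\Omega_{su}+\Omega_{sv}=1.
\end{equation}
Let $\Gamma\subset\cB^\times$ be the group generated by $1+e_1,\dots,1+e_n$. Its elements in
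$1+\cB_{I\setminus\{0\}}$ are central.

\begin{lemma}\label{lem:comm}
If $Q$ is nondegenerate, there is $z\in[\Gamma,\Gamma]\cap(1+\cB_{I\setminus\{0\}})$ with $c(z-1)=1$.
\end{lemma}

\begin{proof}
Relabel so that $(s,u,v)=(1,n-1,n)$. The nested group commutator of $1+e_1,\dots,1+e_n$ is
$z=1+[e_1,[e_2,\dots,[e_{n-1},e_n]\dots]]$. Start from the word with the two letters $n-1,n$ in this order, and
attach $n-2,\dots,1$ successively, each on the left or on the right. Then $z-1$ is the sum of these $2^{n-2}$ words
$w$ and their reversals. So $c(z-1)=\sum_{a<b}N_{ab}\Omega_{ab}$, where $N_{ab}$ counts the $w$ for which $a$ and
$b$ are neighbours in the cyclic word $0w$.

The number $N_{n-1,n}=2^{n-2}$ is even. If $b\le n-2$, exchanging left and right in all the choices shows that
$N_{ab}$ is even. If $a\le n-2<b$, being neighbours prescribes the side of each letter $i$ with
$\max(a,1)\le i\le n-2$ and leaves the others free. So $N_{ab}$ is odd exactly for $a\in\{0,1\}$ and
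$b\in\{n-1,n\}$. Now use \eqref{eq:nondeg}.
\end{proof}

\section{From reciprocity to cancellation}\label{sec:osc}

\subsection{Analytic inputs}
Call a prime $p$ \emph{large} if $\log p>L^{10}$, and \emph{small} otherwise. A \emph{cell} is the set $\cP$ of
primes in an interval $(P,e^{1/L}P]$, where $L\log P\ge L^{11}$ is an integer. The cells partition the large primes.
For a positive integer $d$ put
\[
f(d)=\frac12\log d-\sum_{\ell\le(\log X)^6}\log\Bigl(1-\Bigl(\frac{-d}\ell\Bigr)\frac1\ell\Bigr).
\]
ERH is used through the following standard consequences; see \cite[Ch.~5]{IK} for the first two and
\cite{LO,Serre} for the third.
\begin{enumerate}
\item[(A1)] If $-d$ is fundamental and $4<d\le X^2$, then $f(d)=\log(\pi h(-d))+O(1/\log X)$.
\item[(A2)] Let $\psi$ be a Dirichlet character modulo $m$, and suppose that $\log m$ and $|t|$ are at most
$P^{1/100}$. Then $\E_{p\in\cP}\psi(p)p^{it}$ is $O(P^{-1/3})$ if $\psi$ is nonprincipal, and
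$O(L/(1+|t|))$ in all cases.
\item[(A3)] Let $E/\Q$ be Galois and unramified outside $m$, and suppose that $[E:\Q]$ and $\log m$ are at most
$P^{1/100}$. If $\Xi$ is a class function on its Galois group with mean $0$ and $|\Xi|\le1$, then the average of
$\Xi(\mathrm{Frob}_p)$ over the unramified $p\in\cP$ is $O(P^{-1/3})$.
\end{enumerate}

Write $\psi_\ell=\bigl(\frac\cdot\ell\bigr)$. For $x=\pm1$ the function $-\log(1-x/\ell)$ is a constant plus
$\beta_\ell x$, with $0<\beta_\ell\le2/\ell$. Also $e^{i\theta x}=\cos\theta+ix\sin\theta$. Hence, for large $p$,
a product $\prod_\ell e^{i\theta_\ell\psi_\ell(p)}$ over $\ell\le(\log X)^6$ is a linear combination of real
characters of $p$, and the sum of the absolute values of the coefficients is at most
\begin{equation}\label{eq:l1}
\exp\Bigl(\sum_\ell\min(1,|\theta_\ell|)\Bigr).
\end{equation}
The moduli of these characters are small enough for (A2) and (A3) in every cell.

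\subsection{The estimate}

\begin{proposition}\label{prop:osc}
Let $3\le n\le L/2$, and let $\cP_0,\dots,\cP_n$ be cells below $X^2$ whose lower endpoints satisfy
\[
\log P_0\ge(\log X)^{1-\varepsilon},\qquad\log P_i\ge3^{i-3}L^{10}\quad(1\le i\le n).
\]
Let $Q$ be nondegenerate, $d_1\ge1$ an integer and $|t|\le T$. For $i\in I$ let $Z_i$ be a function of
$(p_0,\dots,p_n)$, independent of $p_i$, with $|Z_i|\le1$. Then
\[
\Bigl|\E\,Z_0\cdots Z_n\,e^{itf(d_1p_0\cdots p_n)}(-1)^{\Theta(p_0,\dots,p_n)}\Bigr|\le e^{-L^6},
\]
where the average is over $p_i\in\cP_i$ and tuples with a repeated prime contribute $0$.
\end{proposition}

\begin{proof}
Put $a_\ell=\min(1,2^{n+1}T/\ell)$. For a configuration of stage $i$, let $W_i$ be the sum of the $a_\ell$ over
the $\ell\le(\log X)^6$ with $\psi_\ell(p_1p_1')=\dots=\psi_\ell(p_ip_i')=-1$. Call the configuration
\emph{balanced} if
\begin{equation}\label{eq:balanced}
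W_a\le\max\bigl((\tfrac12+\tfrac1L)W_{a-1},\,3^nL^9\bigr)\qquad(1\le a\le i).
\end{equation}
Fix the earlier pairs and $p_i$, and put $W=W_{i-1}$ and $b=3^iL^6$. If \eqref{eq:balanced} fails for $a=i$, then
$W>3^nL^9$ and $|\sum a_\ell\psi_\ell(p_ip_i')|>2W/L$, the sum being over the $\ell$ counted in $W$. By (A2), the
$2b$-th moment of this sum over $p_i'\in\cP_i$ is at most $(2bW)^b+O(W^{2b}P_i^{-1/3})$. So the proportion of $p_i'$
for which \eqref{eq:balanced} fails or $p_i'=p_i$ is at most
\begin{equation}\label{eq:rare}
(2L)^{-b}+O(L^{2b}P_i^{-1/3})\le\exp(-3^iL^6).
\end{equation}

Let $g_i=Z_0Z_{i+1}\cdots Z_n\,e^{itf}(-1)^\Theta$. For a configuration of stage $i$ form the product of $g_i$ over
the vertices, conjugated at those with an odd number of primed entries. Let $E_i$ be the absolute value of the
average of this product, where the primes run independently over their cells and only good, balanced
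configurations contribute. We must bound $E_0$.

\emph{Passing to the next stage.} Let $1\le i\le n$, and fix all the primes of a configuration of stage $i-1$ except
$p_i$. Let $\nu(p_i)$ be the list of the components required to vanish in (G1)--(G3) for the sets $K$ with
$i\in K\subset\{1,\dots,i\}$, computed with the single prime $p_i$ of index $i$. It takes at most $2^{N_i}$ values,
with $N_i=O(3^iL^5)$. With two primes of index $i$ the same list is $\nu(p_i)+\nu(p_i')$. Thus, for $p_i\ne p_i'$,
the configuration of stage $i$ is good if and only if both configurations of stage $i-1$ are good and
$\nu(p_i)=\nu(p_i')$.

In $E_{i-1}$, neither the factors $Z_i$ nor the condition of being balanced depend on $p_i$. We split the average
over $p_i$ according to $\nu(p_i)$ and apply the Cauchy--Schwarz inequality to the remaining variables and to
$\nu$, keeping the condition of being balanced. This removes $Z_i$. With \eqref{eq:rare} it gives
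\begin{equation}\label{eq:CS}
E_{i-1}^2\le2^{N_i}\bigl(E_i+\exp(-3^iL^6)\bigr).
\end{equation}
So $E_i\le\exp(-3^iL^6)$ implies $E_{i-1}\le\exp(-3^{i-1}L^6)$. It remains to prove this bound for $i=n$.

\emph{The last stage.} Fix $n$ balanced pairs that satisfy all the conditions not involving $p_0$. Let
$\varphi^\circ$ be defined like $\varphi$, but with no prime of index $0$. By (G1) and \eqref{eq:rp},
$\varphi^\circ(r_p)=1$ for all $p\in S$. By Lemma~\ref{lem:pres}(a), $\varphi^\circ$ induces a surjection
$G_S\to\Gamma$. It is unramified outside $2$ and the $2n$ fixed primes, and $\varphi^\circ(y_{p_0})$ is a Frobenius
element at $p_0$.

Define a class function on $\Gamma$ by $\Xi(g)=(-1)^{c(g-1)}$ for $g\in1+\cB_{I\setminus\{0\}}$, and $\Xi(g)=0$
otherwise. By (G1) and Lemma~\ref{lem:rec}, $\Xi(\mathrm{Frob}_{p_0})$ is the indicator of goodness multiplied by
the product of $(-1)^\Theta$ over the vertices. The factors $Z_0$ do not depend on $p_0$. In the alternating sum of
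$f$ over the vertices, $\frac12\log d$ cancels, and so does every $\ell$ not counted in $W_n$. Each remaining $\ell$
contributes $0$ or $\pm2^n\beta_\ell\psi_\ell(p_0)$. By \eqref{eq:l1}, the factors $e^{itf}$ therefore give a
combination of real characters $\psi(p_0)$ with total mass at most $e^{W_n}$. Since $W_0\ll2^nT\log L$,
\eqref{eq:balanced} gives
\[
W_n\ll T\log L+3^nL^9=o(\log P_0).
\]

For each $\psi$, the product $\Xi\psi$ is a class function on the Galois group of a field of degree at most
$2|\Gamma|\le\exp(O(2^nL^2))=P_0^{o(1)}$. The element $z$ of Lemma~\ref{lem:comm} lifts to the commutator subgroup of
that group. Multiplication by the lift preserves $\psi$ and changes the sign of $\Xi$. So $\Xi\psi$ has mean $0$,
and (A3) gives $E_n\le P_0^{-1/4}\le\exp(-3^nL^6)$.
\end{proof}

\section{Degenerate R\'edei matrices}\label{sec:redei}

\subsection{Boxes and patterns}
A \emph{box} is specified by $e\in\{0,2,3\}$, a set of odd small primes, and $k$ cells in nondecreasing order. Its
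points are the $k$-tuples of primes from these cells. A point with distinct coordinates represents the integer $d$
that is the product of $2^e$, the small primes and the coordinates. Every $d$ with $-d$ fundamental belongs to
exactly one box.

We keep the boxes that contain some $d\le X$, have $k\le10L$, have at most $L/\sqrt{\log L}$ small primes, and whose
last cell satisfies $\log P\ge(\log X)^{1-\varepsilon}$. The others contain
\begin{equation}\label{eq:discard}
O\bigl(X(\log X)^{-2}\bigr)
\end{equation}
integers $d\le X$. Indeed, $\sum_{d\le X}2^{\omega(d)}\ll X\log X$; at most $X(O(\log L))^s/s!$ integers up to $X$
have $s$ or more small prime factors; and $O(Xe^{-\log X/(2\log y)})$ have no prime factor above $y$.

The integers in a box that we keep are at most $e^{10}X$. Each is represented by the same number of points, and at
least half of the points have distinct coordinates. So it suffices to bound proportions of points.

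The \emph{pattern} of a point with distinct coordinates lists the residues of the coordinates modulo $8$, the
symbols $[q/p]$ for $q$ an odd small prime of the box and $p$ a coordinate, and one Legendre symbol for each pair of
coordinates. There are $e^{O(L^2)}$ possible patterns; let $\varpi$ be the reciprocal of their number. Choosing the
coordinates one after another and using (A2), we see that each pattern has density $(1+o(1))\varpi$ in the box.

Call a pattern \emph{admissible} if it makes $-d$ fundamental. Take $p_*$ to be the first coordinate, and index the
large primes in $\cJ$ by their positions. By Proposition~\ref{prop:det}, an admissible pattern determines
$\bar A=A\bmod2$, a form of the R\'edei matrix. Let $V\subset\cJ$ be the set of the $k'=k-1$ coordinates other than
$p_*$, and denote the last coordinate by $0$. Then $s'=|\cJ\setminus V|=o(L)$. A subscript $V$ denotes restriction
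to $V$.

A \emph{test matrix} for the pattern is a nonzero matrix $Q$ over $\F_2$, indexed by $\cJ$, such that
$\bar AQ=Q\bar A$ is the zero or the identity matrix. An admissible pattern is \emph{bad} if $k\le4$, or if
$\bar A_V$ has corank at least $2\sqrt L$, or if some test matrix fails \eqref{eq:nondeg} for all distinct
$s,u,v\in V\setminus\{0\}$.

\subsection{The number of bad patterns}

\begin{lemma}\label{lem:bad}
The proportion of patterns that are bad is at most $e^{o(L)}\bigl((3/4)^k+4^{-L}\bigr)$.
\end{lemma}

\begin{proof}
We may assume $k>4$, and we choose a pattern uniformly at random. Condition on the residues and on the symbols that
involve small primes. This fixes the entries of $\bar A$ outside $\bar A_V$. By quadratic reciprocity, $\bar A_V$ is
a fixed matrix plus a symmetric matrix $\Sigma$. This matrix is uniformly distributed, including its diagonal,
because the symbol $[p_*/p]$ enters only $\bar A_{pp}$. The values of $\Sigma$ on $r$ independent vectors therefore
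equal prescribed vectors with probability at most
\begin{equation}\label{eq:sym}
2^{-rk'+r(r-1)/2}.
\end{equation}
There are at most $4\cdot2^{r(k'-r)}$ subspaces of dimension $r$. So $\bar A_V$ has corank at least $r$ with
probability at most $4\cdot2^{-r^2/2}$. This accounts for the term $4^{-L}$, and we may assume that $\bar A$ has
corank $o(L)$.

Let $\nu$ be the number of primes in $V$ that are $3$ modulo $4$. Then $\bar A_V+\bar A_V^\tp$ has rank at least
$\nu-1$, and
\begin{equation}\label{eq:nu}
\E\,2^{-\nu}=(3/4)^{k'}.
\end{equation}
Suppose that the test matrix $Q$ fails \eqref{eq:nondeg} throughout $V$. Let $E$ be the space of vectors of even
weight supported on $V$; it has codimension $s'+1$. It is spanned by the $\one_s+\one_0$, where $\one_s$ is a unit
vector. The form $\Omega=Q+Q^\tp$ takes the same value $\gamma\in\F_2$ on any two distinct members of this basis.
Hence $\Omega(x,x')=\gamma\,x^\tp x'$ on $E$.

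\emph{Case 1: $Q=\bar A^{-1}$ and $\gamma=0$.} The matrix $\bar A+\bar A^\tp=\bar A\Omega\bar A^\tp$ has rank at most
$2s'+2$. So $\nu\le2s'+3$, which by \eqref{eq:nu} has probability at most $e^{o(L)}(3/4)^k$.

\emph{Case 2: $Q=\bar A^{-1}$ and $\gamma=1$.} Put $B=\bar A+1$. Then $BB^\tp+1=\bar A(\Omega+1)\bar A^\tp$ has rank
at most $2s'+2$, so $B_VB_V^\tp+1$ has rank at most $3s'+2$. Hence at least $2^{k'-3s'-2}$ pairs $(a,b)$ satisfy
$B_V^\tp a=b$ and $B_Vb=a$. These equations prescribe $\Sigma a$ and $\Sigma b$. There are at most $4^{k'}$
independent pairs and $3\cdot2^{k'}$ dependent ones, so by \eqref{eq:sym} the expected number of solutions is at most
$6$. This case has probability at most $e^{o(L)}2^{-k}$.

\emph{Case 3: $\bar AQ=Q\bar A=0$.} Write $Q=\sum_{i\le r}a_ib_i^\tp$, with independent $a_i\in\ker\bar A$ and
independent $b_i\in\ker\bar A^\tp$. Here $1\le r=o(L)$. If $\gamma=1$, comparing ranks gives $k'-2\le2r$, so
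$k=o(L)$ and the lemma is trivial. If $\gamma=0$, the $2r$ linear forms $a_i,b_i$ are dependent on $E$, since
otherwise $\Omega$ would have rank $2r$ there. So there is $(a,b)\ne(0,0)$ with $\bar Aa=\bar A^\tp b=0$ and $a+b$
constant on $V$. Fix the coordinates of $a$ and $b$ outside $V$, in one of $4^{s'}$ ways. The equations then
prescribe $\Sigma a_V$ and $\Sigma b_V$.

If $a_V=b_V\ne0$, they also prescribe $(\bar A_V+\bar A_V^\tp)a_V$. This leaves at most $2^{k'-\nu+1}$ vectors, each
a solution with probability at most $2^{-k'}$, and we apply \eqref{eq:nu}. If $a_V\ne b_V$, there are $2^{k'}$ pairs,
all but two of them independent, and \eqref{eq:sym} gives a total probability $O(2^{-k'})$.

Finally let $a_V=b_V=0$, and drop the conditioning. If $a\ne0$, each $p\in V$ satisfies the nontrivial linear
condition $\sum_qa_q[q/p]=0$. If $b\ne0$, each $q\in V$ satisfies $\sum_pb_p\bar A_{pq}=0$, where $\bar A_{2q}$ is one
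of the four characters of $q$ modulo $8$. This condition is nontrivial unless $b=\one_2$ and $d$ is odd, and then
$\bar A_{22}=1$ contradicts $\bar A^\tp b=0$. The conditions for different primes in $V$ are independent, so the
probability is again $O(2^{-k'})$.
\end{proof}

\section{The count in a box}\label{sec:digits}

Fix a box that we have kept. Let $k_i$ be the number of its coordinates with $\log p>3^iL^{10}$, and put
\begin{equation}\label{eq:j}
j=\min\Bigl(\lfloor L/2\rfloor,\ \min_{i\ge0}(i+k_i)\Bigr).
\end{equation}
Then $j\le k$, and the $a$-th of the last $j$ coordinates has $\log p>3^{a-1}L^{10}$.

\begin{proposition}\label{prop:box}
Put $\delta=e^{o(L)}\bigl((3/4)^k+2^{-j}\bigr)$. Among the points of the box,
\begin{enumerate}
\item[(a)] for each $h$, a proportion at most $\delta/T$ have $-d$ fundamental and $h(-d)=h$;
\item[(b)] a proportion at most $\delta$ have $-d$ fundamental and $2^{L^2}\mid h(-d)$.
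\end{enumerate}
\end{proposition}

\subsection{One binary digit}
Fix an admissible pattern. Let $m\ge2$ and $n=m+1$. Choose $n+1$ coordinates $p_0,\dots,p_n$ in $V$, and fix the
others. Extend the matrix $M$ of Section~\ref{sec:rec} by zeros to $\cJ\times\cJ$.

\begin{lemma}\label{lem:cyl}
On the points with the given pattern, the pair $(\rho(U),A-2^mM)$ is congruent modulo $2^{m+1}$ to a sum of
functions, each independent of one of $p_0,\dots,p_n$.
\end{lemma}

\begin{proof}
For a power series $g$ in the $Y_q$ over $\Z_2$, the value $\rho(g)$ is obtained by substituting $-2$ for $Y_q$ if
$q\mid d$ is odd, $0$ for the other odd $q$, and a fixed even number for $Y_2$. Suppose that $g$ itself depends only
on the $p_i$ with $i\in I_0$. Group its monomials by the least $i\notin I_0$ for which $Y_{p_i}$ does not occur. The
$i$-th group contributes a function independent of $p_i$. The remaining monomials contain every $Y_{p_i}$,
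$i\notin I_0$, and so have degree at least $m+2-|I_0|$. A monomial of degree $a$ contributes a multiple of $2^a$.

Apply this to a lift of $U$ and to the derivatives in \eqref{eq:A}, including the factors $-1/p$ and $b_a$. The
$b_a$ are fixed by the pattern. If $|I_0|\le1$, the remaining monomials vanish modulo $2^{m+1}$. The only other case
is the entry $(p_u,p_v)$ with $u\ne v$, where they contribute $2^mM_{uv}$. Finally, the exponent of $x_q$ in the
abelianization of $y_p$ is congruent to $[q/p]$ for $q\ne p$. So $\rho(y_p)$ is a function of $p$ times a sign fixed
by the pattern.
\end{proof}

The \emph{type} of a square matrix over $\Z_2$ with elementary divisors $2^{\alpha_i}$ is the multiset of the
$\min(\alpha_i,j)$. Fix a type. Let $\cH$ be the set of pairs $(U',A')$ in which $U'\in\Z_2^\times$, the matrix
$A'$ has this type and reduces to $\bar A$, and
\begin{equation}\label{eq:H}
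2^{\omega(d)-1}U'\det A'=h.
\end{equation}
Here $\omega(d)$ is constant on the box. If the type contains $j$, we omit condition \eqref{eq:H}.

\begin{lemma}\label{lem:hyper}
Let $1\le m<j$ be a number that does not occur in the type, and let $(U_0,A_0)\in\cH$. There are a test matrix $Q$
and $\eta\in\F_2$ such that $(U_0+2^mu,A_0+2^mB)\in\cH$, with $u$ and $B$ integral, implies
$\eta u+\tr(QB)\equiv0\pmod2$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the largest exponent of $A_0$. If $\alpha<m$, then \eqref{eq:H} is imposed, and it gives
\[
(1+2^mu/U_0)\det\bigl(1+2^{m-\alpha}\cdot2^\alpha A_0^{-1}B\bigr)=1.
\]
Reduce this modulo $2^{m-\alpha+1}$. We may take $Q=2^\alpha A_0^{-1}\bmod2$, with $\eta=1$ exactly when $\alpha=0$.

Let $\alpha>m$. Diagonalize $A_0$ by unimodular row and column operations, and let $B'$ be the transform of $B$. Let
$K$ be the set of positions with $\alpha_i<m$, and $i_0$ a position with exponent $\alpha$. If $B'_{i_0i_0}$ were odd,
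the principal minor of the transform of $A_0+2^mB$ on $K\cup\{i_0\}$ would have valuation
$m+\sum_{i\in K}\alpha_i$, as one sees from the Schur complement. But for the given type all minors of this size have
larger valuation. So $B'_{i_0i_0}$ is even. Modulo $2$ it equals $b^\tp Ba$ for fixed nonzero vectors with
$\bar Aa=\bar A^\tp b=0$. Take $Q=ab^\tp$ and $\eta=0$.
\end{proof}

\subsection{Combining the two conditions}

\begin{proof}[Proof of Proposition~\ref{prop:box}]
(a) We weight the points by the Fej\'er kernel
\[
\Phi(d)=\int_{-1}^1(1-|x|)\,e^{ixT(f(d)-\log\pi h)}\,dx\ge0.
\]
By (A1), $\Phi(d)\ge1/2$ when $h(-d)=h$.

Fix a pattern, and all coordinates but the last in a way consistent with it. As a function of the last coordinate
$p$, the product of $e^{itf}$ and the indicator of the pattern is $p^{it/2}$ times a periodic function. By
\eqref{eq:l1}, for $|t|\le T$ the latter is a combination of real characters of total mass
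$\exp(O(T\log L))=P^{o(1)}$. The coefficient of the principal character is its mean. In absolute value this is at most
the density of the reduced residue classes allowed by the pattern. Apply (A2), integrate over $t=xT$, and average
over the other coordinates. This gives
\begin{equation}\label{eq:arch}
\E\,\Phi\,\one_{\rm pattern}\ll\varpi L^2/T.
\end{equation}
By Lemma~\ref{lem:bad}, and since $4^{-L}\le2^{-j}$, the bad patterns contribute at most $\delta/T$.

Now fix an admissible pattern that is not bad. Only $o(L)$ of the $\alpha_i$ are nonzero, and $j\le L$. So there are
$e^{o(L)}$ possible types, and we fix one. Let $\cH_m$ be the reduction of $\cH$ modulo $2^m$, and put
\[
R_m=\E\,\Phi\,\one_{\rm pattern}\,\one\bigl[(\rho(U),A)\bmod2^m\in\cH_m\bigr].
\]
The $R_m$ are nonincreasing. By Proposition~\ref{prop:det}, the points with this pattern and type and with $h(-d)=h$
have proportion at most $2R_m$, for every $m$. We claim that
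\begin{equation}\label{eq:halve}
R_{m+1}\le\tfrac12R_m+e^{-L^5}
\end{equation}
if $2\le m\le j-3$ and $m$ does not occur in the type.

For each of the $e^{O(L^3)}$ classes in $\cH_m$, choose a representative $(U_0,A_0)\in\cH$, and take $Q$ and $\eta$
from Lemma~\ref{lem:hyper}. Define a function $\Psi$ of pairs modulo $2^{m+1}$, supported on this class, by
\[
\Psi(U_0+2^mu,A_0+2^mB)=(-1)^{\eta u+\tr(QB)}.
\]
Then $\one_{\cH_{m+1}}\le\frac12\one_{\cH_m}+\frac12\sum\Psi$. So it suffices to show that each
$\E\,\Phi\,\one_{\rm pattern}\Psi(\rho(U),A)$ is at most $e^{O(L^3)-L^6}$ in absolute value.

As the pattern is not bad, $Q$ satisfies \eqref{eq:nondeg} for some $s,u,v\in V$. Let $p_0$ be the last coordinate.
Choose $n=m+1$ further coordinates, namely $s,u,v$ and $n-3$ others among the last $j-1$. List them as
$p_1,\dots,p_n$ in increasing order of position, and fix the remaining coordinates. By \eqref{eq:j}, the cells satisfy
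the hypotheses of Proposition~\ref{prop:osc}. We have
\[
\Psi(\rho(U),A)=(-1)^\Theta\,\Psi(\rho(U),A-2^mM).
\]
Expand $\Psi$ in the additive characters of the group of pairs modulo $2^{m+1}$, which has order $e^{O(L^3)}$. By
Lemma~\ref{lem:cyl}, each character of $(\rho(U),A-2^mM)$ has, on the pattern, the form $Z_0\cdots Z_n$ of
Proposition~\ref{prop:osc}. So has $\one_{\rm pattern}$, which is a product of functions of at most two coordinates.
Also $\Phi$ is an average of unimodular multiples of $e^{itf}$ with $|t|\le T$. Proposition~\ref{prop:osc} now gives
\eqref{eq:halve}.

There are $j-o(L)$ values of $m$ to which \eqref{eq:halve} applies. With \eqref{eq:arch}, some $R_m$ is therefore at
most $e^{o(L)}2^{-j}\varpi/T+2e^{-L^5}$. Summing over types and patterns proves (a).

(b) If the pattern is not bad and the type does not contain $j$, then
$v_2(h(-d))\le\omega(d)+o(L)\,j<L^2$. For a type that contains $j$, the set $\cH$ does not involve $h$. So the
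argument of (a) applies with $\Phi=1$, and with $O(\varpi)$ on the right of \eqref{eq:arch}.
\end{proof}

\section{Results and comparisons}\label{sec:results}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
For $0<z<1$ and $y\ge2$, the standard upper bound for sums of multiplicative functions \cite[Thm.~01]{HT} gives
\[
\sum_{d\le e^{10}X}z^{\#\{p\mid d:\ p>y\}}\ll X\Bigl(\frac{\log y}{\log X}\Bigr)^{1-z}.
\]
So the sum of $(3/4)^k$ over the integers in our boxes is at most $X(\log X)^{-1/4+o(1)}$. By \eqref{eq:j},
$2^{-j}\ll2^{-L/2}+\sum_i2^{-i-k_i}$. Hence the sum of $2^{-j}$ is
\[
\ll X2^{-L/2}+X\sum_{i\ge0}2^{-i}\Bigl(\frac{3^iL^{10}}{\log X}\Bigr)^{1/2}\ll X(\log X)^{-1/3}.
\]
By Proposition~\ref{prop:box}(a) and \eqref{eq:discard}, at most $X(\log X)^{-5/4+2\varepsilon+o(1)}$ values
$d\le X$ have $h(-d)=h$. Since $\varepsilon$ can be taken arbitrarily small, the theorem follows.
\end{proof}

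In the same way, Proposition~\ref{prop:box}(b) gives
\begin{equation}\label{eq:tail}
\#\{d\le X:\ 2^{L^2}\mid h(-d)\}\le X(\log X)^{-1/4+o(1)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under ERH, $1/\log\log d\ll L(1,\chi)\ll\log\log d$ \cite{Littlewood}. So for large $h$, the equation $h(-d)=h$
implies $d\ll h^2(\log\log h)^2$. Apply Theorem~\ref{thm:count}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
We may discard the $d\le X/(\log X)^2$. By Littlewood's bounds, $\log h(-d)$ then lies in an interval of length
$O(L)$. In (a) this leaves $O(L)$ values of $h$. In (b) we may assume $a<L^2$ by \eqref{eq:tail}. There are
$O(\log X)$ choices of $b$, and for given $a,b,m$ there are $O(L)$ choices of $c$. This leaves $O(L^3\log X)$ values
of $h$. In both cases apply Theorem~\ref{thm:count} to each value.
\end{proof}

\subsection*{Comparisons}
\emph{The earlier bounds.} Estimate \eqref{eq:arch} alone gives the exponent $1$. It corresponds to the results of
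\cite{Sound,Lamzouri}, which do not need ERH. The gain comes from \eqref{eq:halve}, which holds in the presence of
the weight $\Phi$. Taking $n$ differences multiplies the frequency $t$ by $2^n$, but it retains only a proportion
$2^{-n}$ of the Euler factors. This is why the $2$-adic saving is not paid for by a shorter range of $t$.

\emph{Smith's method.} In \cite{Smith} the invariants studied are the $2^m$-ranks of the class group, which determine
the power of $2$ in $h(-d)$. Here the unit factor matters as well. Lemma~\ref{lem:unit} confines the unknown part of
that factor to one power series $U$, and by Lemma~\ref{lem:cyl} this disappears on taking differences.

\emph{Limits of the method.} The exponent $1/4$ comes from \eqref{eq:nu}. It reflects the discriminants for which a
product of primes congruent to $1$ modulo $4$ lies in both kernels of the R\'edei matrix. These have a symmetric test
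matrix, for which Lemma~\ref{lem:comm} gives nothing. More fundamentally, each binary digit uses up one prime factor
of $d$, and the mean of $2^{-\omega(d)}$ has order $(\log X)^{-1/2}$. So this argument cannot pass the exponent
$3/2$. A bound $\cF(h)\ll h^{2-c}$ with $c>0$ remains open.

\section{Contributions of AI}

The arguments and the text of this paper were produced by an AI system. They have not been refereed or formally
verified, and they use no machine computation.

\end{document}
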